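\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbf E}
\def\cD{{\cal D}}
\def\cH{{\cal H}}
\def\cI{{\cal I}}
\def\cK{{\cal K}}
\def\cP{{\cal P}}
\def\cB{{\cal B}}
\def\cW{{\cal W}}
\def\eps{\varepsilon}
\def\om{\omega}
\def\hu{\widehat u}
\def\tu{\widetilde u}

\title{\textsc{Shocks in multi-component lattice gases:\\ the Eulerian hydrodynamic limit with\\ arbitrarily slowly growing viscosity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-dimensional lattice gases with several conservation laws and product stationary measures under Eulerian scaling. The reversible part of the dynamics on $n$ sites is speeded up by an extra factor $\sigma(n)$, of which we ask only that $1\ll\sigma(n)\ll n$.

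For two conserved quantities we prove convergence to the unique entropy solution of small total variation, through the formation and the interactions of shocks and on arbitrary time intervals. The fluxes must be strictly hyperbolic and genuinely nonlinear at one state and satisfy an open convexity condition. No algebraic structure is required. For any number of conserved quantities, and without the convexity condition, we prove the same for piecewise smooth solutions with weak, non-interacting shocks of the extreme families. In both cases the relative entropy with respect to local equilibrium stays $o(n)$.

The proof extends the relative entropy method beyond the smooth regime. The microscopic relative entropy is given spatial weights, and the reference measure is steered by observations of the particle system.
\end{abstract}

\section{Introduction}

\subsection{The PDE to be derived and the problem of shocks}

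A one-dimensional lattice gas with $d$ conserved quantities is expected to obey, under Eulerian scaling, a hyperbolic system
\begin{equation}\label{pde}
\partial_tu+\partial_xf(u)=0,\qquad u(t,x)\in\cD\subset\R^d .
\end{equation}
Here $u$ is the vector of densities, $f$ is the equilibrium current and $\cD$ is a convex polytope. Solutions typically develop shocks, however small and smooth the initial data are.

The gas lives on $n$ sites and has generator $n(L+\sigma K)$. The asymmetric part $L$ produces the flux. The reversible part $K$ produces a viscosity of order $\sigma/n$, which disappears in the limit. Three methods have been used to derive \eqref{pde}.

\smallskip\noindent
--- While the solution is smooth, Yau's relative entropy method \cite{yau} applies to general systems, even with $\sigma=1$, see \cite{tv03}. The universal low density limit of T\'oth and Valk\'o \cite{tv05}, whose class of models we adopt, rests on this method and therefore stops at the first shock.

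\noindent
--- For attractive systems with $d=1$, coupling gives the entropy solution for all times \cite{rez}. General multi-component systems have no such monotonicity.

\noindent
--- Stochastic compensated compactness passes the shocks for particular systems with $d=2$, such as Leroux's system \cite{ft} and isothermal elastodynamics \cite{fritz}. These works need $\sigma\gg\sqrt n$ and give convergence to a set of weak solutions. They leave the uniqueness of the limit open.

\smallskip
Our aim is to derive \eqref{pde} beyond the shocks, with a unique limit, for systems without special structure and for $\sigma$ tending to infinity \emph{arbitrarily slowly}. Theorem \ref{thm:bv} treats two-component systems and solutions of small total variation, which may have infinitely many shocks. Theorem \ref{thm:ps} treats any number of components and piecewise smooth solutions.

On the pde side we follow the method of weighted relative entropy with shifts, also called $a$-contraction. Its viscous form is due to Kang and Vasseur \cite{kv}, whose nonlinear Poincar\'e inequality we use. See \cite{kmv} for general viscous systems. The combination with front tracking is due to Chen, Krupa and Vasseur \cite{ckv}, and to Chen, Kang and Vasseur \cite{ckav} for the Navier--Stokes equations. Quantitative control of the shifts appears in \cite{cfk1}, and weights across rarefactions in \cite{cfk2}. On the probabilistic side, the comparison of microscopic with thermodynamic entropy goes back to \cite{kos}, and microscopic entropy fluxes to the work of Jensen and Varadhan \cite{var}.

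The new elements are the following.
\begin{enumerate}[(a)]
\item For slowly growing $\sigma$ the usual block estimates are too weak to compute the entropy production of the empirical densities. We put the weights on the \emph{microscopic} relative entropy instead, by integrating the entropies of marginals over the level sets of the weight. Where the weight and the reference state are constant, no error arises.
\item The shifts must depend on the random configuration. We observe the system at the rings of a slow clock and condition on the outcome. The information gained is $o(n)$.
\item The viscous equation enters only inside the shock layers, through a variational inequality. This holds for general fluxes and viscosity matrices and for arbitrarily large perturbations. There are boundedly many layers, so qualitative local equilibrium suffices and no spectral gap bound is needed.
\end{enumerate}

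We do not reach bounded $\sigma$. For fixed $\sigma$ we obtain an error which tends to zero as $\sigma$ grows (Corollary \ref{cor}). Shocks must be weak, and Theorem \ref{thm:bv} needs the global condition (G) below, which we use only for rarefaction waves.

\subsection{The structure of the paper}

Section \ref{s:models} defines the models and Section \ref{s:main} states the results. Section \ref{s:prep} introduces the weighted entropy. Section \ref{s:tools} states the probabilistic tools, and Section \ref{s:waves} applies them to single waves. The theorems are proved in Section \ref{s:proof}. The postponed proofs are in Section \ref{s:pdeproof} (pde) and Section \ref{s:toolsproof} (probability). The Appendix verifies the hypotheses for a two-lane model of \cite{tv05}.

\section{Microscopic models}\label{s:models}

\subsection{State space, rates, generators}

Let $\Omega$ be a finite set and $\pi$ a strictly positive probability measure on it. The conserved quantities are the components of $\zeta:\Omega\to\Z^d$, $d\ge2$. We assume that the convex hull $\cD$ of $\zeta(\Omega)$ has nonempty interior. Configurations are elements of $\Omega^{\T^n}$, where $\T^n=\Z/n\Z$, and $\zeta_j=\zeta(\om_j)$.

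A pair $\om=(\om_1,\om_2)$ of neighboring spins jumps to $\om'=(\om_1',\om_2')$ with rate $r(\om;\om')$ under $L$ and $s(\om;\om')$ under $K$. The jump carries the amount $\Delta=\zeta(\om_2')-\zeta(\om_2)$ to the right. We write $\pi(\om)=\pi(\om_1)\pi(\om_2)$ and impose the following conditions.
\begin{enumerate}[(A)]
\item \emph{Conservation.} Jumps of positive rate preserve $\zeta(\om_1)+\zeta(\om_2)$.
\item \emph{Irreducibility.} On every interval of at least two sites, the $s$-jumps connect any two configurations with the same $\sum\zeta_j$.
\item \emph{Stationarity.} For some $q:\Omega\to\R$,
\[
\sum_{\om'}\Big(\frac{\pi(\om')}{\pi(\om)}r(\om';\om)-r(\om;\om')\Big)=q(\om_1)-q(\om_2).
\]
\item \emph{Reversibility.} $\pi(\om)s(\om;\om')=\pi(\om')s(\om';\om)$.
\item \emph{Gradient condition for $K$.} $\sum_{\om'}s(\om;\om')\Delta=\kappa(\om_1)-\kappa(\om_2)$ for some $\kappa:\Omega\to\R^d$.
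\end{enumerate}
Up to an affine change of $\zeta$, these follow from the conditions of \cite{tv05}. We need neither the reflection symmetry nor the uniform logarithmic Sobolev inequality assumed there. If the $r$-jumps are irreducible on intervals, a suitable $K$ always exists: resample each pair given its sum, so that $\kappa=\zeta/2$.

The process has generator $nG$, where
\begin{equation}\label{sigma}
G=L+\sigma K,\qquad \sigma=\sigma(n)\to\infty,\qquad \sigma/n\to0 .
\end{equation}
Its law at time $t$ is $\mu_t$. The contributions of a bond $b=(j,j+1)$ are denoted by $L_b$ and $K_b$.

\subsection{Expectations and fluxes}

For $u\in\cD$ let $\pi_u$ minimize the relative entropy $H(\cdot|\pi)$ among laws under which $\zeta$ has mean $u$, and let $S(u)$ be the minimum. Both are continuous on $\cD$. In the interior, $\pi_u\propto e^{\theta\cdot\zeta}\pi$ with $\theta=\nabla S(u)$. With $\E_u$ denoting expectation under products of $\pi_u$, put
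\[
f(u)=\E_u\sum_{\om'}r\Delta,\quad A(u)=\tfrac12\E_u\sum_{\om'}s\,\Delta\otimes\Delta,\quad \kappa(u)=\E_u\kappa,\quad q(u)=\E_uq .
\]
Multiplying (C) and (E) by $\zeta_1$ and taking expectations gives
\begin{equation}\label{onsager}
\nabla_\theta q=-f,\qquad D_\theta\kappa=A .
\end{equation}
Thus $\nabla^2S\,Df$ is symmetric, and $Q=\nabla S\cdot f+q$ is the entropy flux belonging to $S$. By (B), $A$ is positive definite in the interior. Hence $\kappa$ is the gradient of a strictly convex function of $\theta$.

For a jump of positive rate, conservation gives $\pi_u(\om)\le C\min\{\pi_u(\om_2),\pi_u(\om_2')\}$. Therefore
\begin{equation}\label{bdry}
|\nabla S(u)\cdot\Delta|\le C+|\log\pi_u(\om)| ,
\end{equation}
so $\nabla S\cdot f$, $Q$ and $A\nabla S$ extend continuously to $\cD$. For interior $v$ and $w=u-v$ define
\begin{gather*}
S(u|v)=S(u)-S(v)-\nabla S(v)\cdot w=H(\pi_u|\pi_v),\qquad f(u|v)=f(u)-f(v)-Df(v)w,\\
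Q(u|v)=Q(u)-Q(v)-\nabla S(v)\cdot(f(u)-f(v)).
\end{gather*}
For $v$ in a compact subset of the interior and \emph{all} $u\in\cD$,
\begin{equation}\label{quad}
S(u|v)\asymp|w|^2,\qquad |f(u|v)|+|Q(u|v)|\le C|w|^2,\qquad |\kappa(u)-\kappa(v)|\asymp|w| .
\end{equation}
The last lower bound follows by integrating $A$ along a ray in $\theta$.

\section{The main results}\label{s:main}

\subsection{Conditions on the macroscopic fluxes}

Let $\lambda_1\le\dots\le\lambda_d$ be the eigenvalues of $Df$. For a simple eigenvalue choose a right eigenvector $e_i$ with $e_i\cdot\nabla^2S\,e_i=1$. Then $l_i=\nabla^2S\,e_i$ is a left eigenvector. The family is \emph{genuinely nonlinear} if
\[
g_i:=\nabla\lambda_i\cdot e_i=l_i\cdot D^2f(e_i,e_i)\ne0,
\]
and we orient $e_i$ so that $g_i>0$. For Theorem \ref{thm:bv} we take $d=2$ and fix an interior state $\bar u$ with two properties.
\begin{enumerate}
\item[(F)] At $\bar u$ we have $\lambda_1<\lambda_2$, and both families are genuinely nonlinear.
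\item[(G)] There are $k_1,k_2\in\R$ and $c>0$ such that for $i=1,2$ and $u\in\cD$
\[
l_i(\bar u)\cdot f(u|\bar u)+k_i\big(Q(u|\bar u)-\lambda_i(\bar u)S(u|\bar u)\big)\ge c|u-\bar u|^2 .
\]
\end{enumerate}
Condition (G) is a weighted relative of the convexity assumption in \cite{ckv}. Under (F) it holds automatically for $u$ near $\bar u$ if $k_1$ and $-k_2$ are large, so it concerns the distant states. Both conditions persist under small changes of $\bar u$ and of the rates.

We recall the pde theory under (F). On the line, data of small total variation which equal $\bar u$ outside a bounded set have global solutions. These form an $L^1$-Lipschitz semigroup with finite speed of propagation \cite{bressan}. By Bressan and Guerra \cite{bg}, every $L^1$-continuous weak solution whose total variation stays small, and which satisfies
\begin{equation}\label{entineq}
\partial_tS(u)+\partial_xQ(u)\le0,
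\end{equation}
is a trajectory of this semigroup. On $\T=\R/\Z$, \emph{the entropy solution} is the one which agrees with the semigroup in every triangle of determinacy.

\subsection{The hydrodynamic limit}

Given a solution $u$, taken right continuous in $x$, the local equilibrium measure is
\[
\nu_t=\prod_{j\in\T^n}\pi_{u(t,j/n)}.
\]

\begin{theorem}\label{thm:bv}
Let $d=2$ and assume (A)--(G). There is $\eps_0>0$ such that the following holds for every $T<\infty$ and every sequence $\sigma(n)$ satisfying \eqref{sigma}. Let $u$ be the entropy solution of \eqref{pde} on $[0,T]\times\T$, and suppose that
\begin{equation}\label{small}
\|u(t)-\bar u\|_\infty+{\rm TV}\,u(t)\le\eps_0,\qquad 0\le t\le T .
\end{equation}
Then
\begin{equation}\label{hdl}
H(\mu_0|\nu_0)=o(n)\quad\text{implies}\quad\sup_{t\le T}H(\mu_t|\nu_t)=o(n).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:ps}
Let $d\ge2$ and assume (A)--(E) and \eqref{sigma}. Let $\cK_0$ be a compact set of interior states at which $\lambda_1$ and $\lambda_d$ are simple and genuinely nonlinear. There is $\eps_0>0$ such that \eqref{hdl} holds for every weak solution $u$ on $[0,T]\times\T$ with the following properties.
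\begin{enumerate}[(i)]
\item It takes values in a compact subset of the interior of $\cD$, and it is smooth up to both sides of finitely many disjoint smooth curves $x=\gamma(t)$, $0\le t\le T$.
\item Along each curve it has a Lax shock of family $1$ or $d$, with left state in $\cK_0$ and strength in $(0,\eps_0]$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
(1) If \eqref{small} holds at $t=0$ with a sufficiently small constant in place of $\eps_0$, it holds for all times. For bounded times this is Glimm's estimate, and for large times it is the decay theorem of Glimm and Lax \cite{gl,bcm}. Theorem \ref{thm:bv} is then global in time.

(2) In Theorem \ref{thm:ps} the smooth part of the solution need not be small. For $d=2$ every shock belongs to an extreme family.

(3) The limit does not depend on $K$ or on $\sigma(n)$. The viscosity matrix $D\kappa$ need not be scalar or commute with $Df$.

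\begin{corollary}\label{cor}
In the setting of either theorem, let $H(\mu_0|\nu_0)=o(n)$.
\begin{enumerate}[(i)]
\item For continuous $\varphi$ and $t\le T$, $\frac1n\sum_j\varphi(j/n)\zeta_j(t)\to\int_\T\varphi(x)u(t,x)\,dx$ in probability.
\item If $\sigma$ is kept fixed as $n\to\infty$, then
$\lim_{\sigma\to\infty}\limsup_{n\to\infty}\sup_{t\le T}\frac1nH(\mu_t|\nu_t)=0$.
\end{enumerate}
\end{corollary}

Part (i) follows from the entropy inequality. If (ii) failed, a diagonal choice of $\sigma(n)$ would contradict \eqref{hdl}.

\section{Notation and preparatory computations}\label{s:prep}

\subsection{Why the direct approach fails}

For a smooth solution, Yau's method bounds the growth rate of the relative entropy by $C\|\partial_xu\|_\infty$. In a viscous shock layer this is of order $n/\sigma$, and Gr\"onwall's lemma is useless. Two effects are responsible. Perturbations displace the shock, so the reference measure has to follow it. Waves of the other families may be amplified when they cross it, so the two sides have to carry different weights.

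\subsection{Profiles and the weighted entropy}

From now on site $j$ has coordinate $x=j/\sigma$, and primes on functions of $x$ denote $d/dx$. An absolute constant $\vartheta\in(0,1/2)$ is specified in \eqref{kv}. The parameters $\delta\in(0,\vartheta/2]$ and $\tau\in\{2,3,\dots\}$ stay fixed as $n\to\infty$. The constants $c,C$ do not depend on $n,\delta,\tau$, while $C_\delta$ may depend on $\delta$. Reference states lie in a fixed compact convex subset $\cK$ of the interior of $\cD$.

A \emph{profile} is a pair $z=(a,v)$ of $C^3$ functions of $x$, depending on $n$, such that:
\begin{itemize}
\item $\delta\le a\le2$, $v\in\cK$, and $\sum_{k=1}^3\int(|a^{(k)}|+|v^{(k)}|)\,dx\le C_\delta$;
\item $a$ is monotone on each of at most $C_\delta$ intervals, called \emph{windows}, which are at mutual distance at least $1$, and $a$ is constant between them;
\item $\int_{\{a<1\}}a'^2\,dx\to0$.
\end{itemize}
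We write $\theta=\nabla S(v)$, $a_j=a(j/\sigma)$, $v_j=v(j/\sigma)$ and $\nu^v=\prod_j\pi_{v_j}$. For a set $U$ of sites, $H_U$ is the relative entropy of the marginals on $U$. With $U_\ell=\{j:a_j>\ell\}$, define
\begin{gather*}
F_U(\om)=\log\frac{\mu(\om_U)}{\nu^v(\om_U)},\qquad F(\om;\mu,z)=\int_0^\infty F_{U_\ell}(\om)\,d\ell,\\
\cH(\mu;z)=\E_\mu F=\int_0^\infty H_{U_\ell}(\mu|\nu^v)\,d\ell .
\end{gather*}
This \emph{weighted relative entropy} is nonnegative, increasing in $a$, and homogeneous of degree one in $a$. Adding a site to $U$ increases $H_U$ by at most a constant, so
\begin{equation}\label{lip}
\cH(\mu;\widetilde a,\widetilde v)\le\cH(\mu;a,v)+C\sum_j\big((\widetilde a_j-a_j)_++|\widetilde v_j-v_j|\big).
\end{equation}
For arbitrary $v_j,\widetilde v_j\in\cK$, the entropy inequality gives
\begin{equation}\label{compare}
H_U(\mu|\nu^{\widetilde v})\le2H_U(\mu|\nu^v)+C\sum_{j\in U}|\widetilde v_j-v_j|^2 .
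\end{equation}

\subsection{Random updates}

An \emph{update} of $z$ consists of at most $\tau^{C_\delta}$ profiles $z^\iota=(a^\iota,v^\iota)$ and a rule choosing $\iota$ as a function of the configuration. Each $a^\iota$ is obtained by translating the part of $a$ in each window by at most $C\tau$ sites. We put
\[
\dot a=\frac\sigma\tau(a^\iota-a),\qquad\dot v=\frac\sigma\tau(v^\iota-v),
\]
and require $\int(|\dot v|+|\dot v'|)\,dx\le C_\delta$. For a law $\mu$ whose support is closed under the jumps, set
\begin{equation}\label{Gamma}
\Gamma=\E_\mu[GF]+\frac1\tau\Big(\sum_\iota\mu(\iota)\,\cH\big(\mu(\cdot|\iota);z^\iota\big)-\cH(\mu;z)\Big).
\end{equation}

Let an independent Poisson clock ring at rate $n/\tau$. At each ring we make an update, possibly followed by a further \emph{adjustment} of the profile. Both may depend on the history $\mathbf i$, which is the list of indices chosen so far. Thus $\mathbf i$ determines the current profile $z^{\mathbf i}$. The particle system itself is not affected. Let $\mu_t^{\mathbf i}$ be its conditional law given the history at time $t$.

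Fix $T_0$. For $t\le T_0$, let $\overline\E$ denote expectation restricted to the event that there have been at most $2nT_0/\tau$ rings. This event is independent of the particle system, and its probability tends to one.

\begin{lemma}\label{l:evol}
The function $h(t)=\frac1n\overline\E\,\cH(\mu_t^{\mathbf i};z^{\mathbf i})$ satisfies
\[
h(t)\le h(0)+\int_0^t\overline\E\,\Gamma\,ds+\frac1nJ(t),
\]
where $J(t)$ is the expected total increase of $\cH$ caused by the adjustments.
\end{lemma}

\begin{proof}
Let $p^{\mathbf i}(\om)$ be the joint probability of history and configuration. For $t>0$ its support does not depend on $t$ and is closed under the jumps. The function $p\mapsto|p|\,\cH(p/|p|;z^{\mathbf i})$ has gradient $F(\cdot\,;p/|p|,z^{\mathbf i})$. The forward equation for $p^{\mathbf i}$ has three terms: the action of $nG$, the loss at rate $n/\tau$, and the gain from the preceding history. The first two give the first and the last term of \eqref{Gamma}. For the gain, use $\E_{\mu'}F(\cdot\,;\mu,z)\le\cH(\mu';z)$, which expresses the positivity of $H_U(\mu'|\mu)$. The gain terms of histories which are too long are absent, and their bounds in \eqref{Gamma} are nonnegative.
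\end{proof}

\section{Tools}\label{s:tools}

All statements here concern sequences of laws, profiles and updates indexed by $n$. The proofs are in Section \ref{s:toolsproof}.

\subsection{Dissipation and local equilibrium}

Let $b=(j,j+1)\subset U$. For an $s$-jump $\om_U\to\om_U'$ across $b$ put
\[
\alpha=\mu(\om_U)s(\om;\om'),\qquad\alpha^*=\mu(\om'_U)s(\om';\om),\qquad\xi=(\theta_{j+1}-\theta_j)\cdot\Delta=O(1/\sigma).
\]
Summing over all configurations and jumps, define
\[
I_b(U)=2\sigma\sum X^2,\qquad X=(1+\xi/4)\sqrt\alpha-(1-\xi/4)\sqrt{\alpha^*}.
\]
Since $(\sqrt x-\sqrt y)^2$ is subadditive, $I_b(U)$ increases with $U$. Let
\[
U_*=\{j:a_j\ge1\},\qquad I=\sum_bI_b(\T^n),\qquad I_*=\sum_{b\subset U_*}I_b(U_*).
\]
Let $m=m(n)\to\infty$ sufficiently slowly compared with $\sigma$. Denote by $\hu_j$ the average of $\zeta$ over $B_j=[j-m^2,j+m^2]$, and put $\hu(x)=\hu_{\lfloor\sigma x\rfloor}$.

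\begin{lemma}[Local equilibrium]\label{l:le}
If $I$ stays bounded, the following hold uniformly in $j$ and $U$.
\begin{enumerate}[(a)]
\item For a function $\phi$ of two neighboring spins, its average over $B_j$ differs from $\E_{\hu_j}\phi$ by $o(1)$ in $L^1(\mu)$.
\item Suppose that $U$ contains at least $m$ sites of $B_j$ and misses at least $m$, among them $j$ and $j+1$. Then the conditional law of $(\om_j,\om_{j+1})$ given $\om_U$ differs from $\pi_{\hu_j}\otimes\pi_{\hu_j}$ by $o(1)$ in $L^1(\mu)$.
\item If $U$ is a union of boundedly many arcs and $\widetilde v_j\in\cK$ are arbitrary, then
$H_U(\mu|\nu^{\widetilde v})=\E_\mu\sum_{j\in U}S(\hu_j|\widetilde v_j)+o(n)$.
\end{enumerate}
\end{lemma}

For $\tu:\R\to\cK$ with $\theta=\nabla S(\tu)$, and measurable $u:\R\to\cD$, put
\begin{equation}\label{cI}
\cI(u)=\sup_{\phi\in C_c^\infty}\int\big(-2\phi'\cdot\kappa(u)-2\phi\cdot A(u)\theta'-\phi\cdot A(u)\phi\big)\,dx .
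\end{equation}

\begin{lemma}[Lower bound on the dissipation]\label{l:diss}
Let $I$ stay bounded. Suppose that $a\ge1$ on $\cW=[-R,R]$, where $R\to\infty$, and that $v\to\tu$ in $C^1_{\rm loc}$. Then $\hu$ is tight in $L^2_{\rm loc}(\R)$. If it converges in law to $u$, then
\[
\liminf_{n\to\infty}\sum_{b\subset\cW}I_b(U_*)\ge\E\,\cI(u).
\]
\end{lemma}

\subsection{The entropy balance}

With $w=u-v$, define
\begin{equation}\label{cP}
\begin{split}
\cP(u)={}&\dot aS(u|v)+a'Q(u|v)-a\theta'\cdot f(u|v)\\
&-a\,\nabla^2S(v)w\cdot\big(\dot v+f(v)'-\kappa(v)''\big)+C_1\big(|\theta''|+|\theta'|^2+a'^2\big)|w|^2 .
\end{split}
\end{equation}

\begin{proposition}\label{p:bal}
There is $C_1$, depending only on the model and on $\cK$, for which the following hold.
\begin{enumerate}[(i)]
\item $\Gamma\le C_{\delta,\tau}-\delta I/2$.
\item If $I$ stays bounded, then
\[
\Gamma\le\E_\mu\int\cP(\hu)\,dx-(1-\vartheta)I_*+C_\delta\tau^{-1/4}+o(1).
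\]
\end{enumerate}
\end{proposition}

To bound $\Gamma$ uniformly over laws and profiles, we may choose a nearly worst case for each $n$ and pass to a subsequence. By (i), only subsequences with bounded $I$ matter. We use this remark without further mention.

\section{Single waves}\label{s:waves}

Fix $R=R(n)\to\infty$ such that $R\sigma$ is an integer and $R\sigma=o(n)$. We describe three kinds of windows $\cW$, each a translate of $[-R,R]$. Each has a velocity $V$, and an update translates it by $\lfloor\tau V\rfloor$ sites. Thus, for the part of the profile in that window,
\begin{equation}\label{move}
\dot a=-Va',\qquad\dot v=-Vv',\qquad\text{up to $C_\delta/\tau+o(1)$ in $L^1(dx)$.}
\end{equation}
We denote by $\Psi_i(\eps,u)$ the Lax wave curve through $u$. For $\eps\ge0$ it is the flow of $e_i$, and for $\eps<0$ it is the shock curve, parametrized with second order contact.

\subsection{Shocks}

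Let $i\in\{1,d\}$, and let $\lambda_i$ be simple and genuinely nonlinear at $\bar u$. Write $g,e,l$ for $g_i,e_i,l_i$ at $\bar u$, and $A_0=l\cdot A(\bar u)l$. Consider a shock from $u_-$ to $u_+=\Psi_i(-\eps,u_-)$, $\eps>0$, with Rankine--Hugoniot speed $\lambda$. The next lemma is classical \cite{mp}.

\begin{lemma}\label{l:prof}
For $(u_-,\eps)$ near $(\bar u,0)$ there are a solution of
\begin{equation}\label{ode}
\kappa(\tu)'=f(\tu)-f(u_-)-\lambda(\tu-u_-),\qquad\tu(\pm\infty)=u_\pm,
\end{equation}
and an increasing bijection $y:\R\to(0,1)$ with $y(0)=1/2$, both depending smoothly on $(u_-,\eps)$. As $(u_-,\eps)\to(\bar u,0)$ we have, with $\theta=\nabla S(\tu)$ and uniformly in $x$,
\[
y'=\Big(\frac g{2A_0}+o(1)\Big)\eps\,y(1-y),\qquad\theta'=-\eps y'(l+o(1)),\qquad|\theta''|\le C\eps^2y' .
\]
\end{lemma}

For a constant $M$, take the weight $a=a_--M\eps y$ if $i=1$, and $a=a_-+M\eps y$ if $i=d$. For $u:\R\to\cD$ and $w=u-\tu$ define
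\begin{align*}
Y(u)&=\int\big(-a'S(u|\tu)+a\theta'\cdot w\big)\,dx,\\
\cB(u)&=\int\Big(a'(Q-\lambda S)(u|\tu)-a\theta'\cdot f(u|\tu)+C_1\big(|\theta''|+|\theta'|^2+a'^2\big)|w|^2\Big)dx .
\end{align*}
Given $0<c_0\le\Lambda$, let $V(u)-\lambda$ be the point nearest to $-MY(u)/\eps$ in the interval $[-\Lambda,c_0]$ if $i=1$, and in $[-c_0,\Lambda]$ if $i=d$. Then
\begin{equation}\label{gain}
(V-\lambda)Y\le-\frac\eps M(V-\lambda)^2 .
\end{equation}

\begin{proposition}[Shock inequality]\label{p:shock}
Given $C_1$ and $c_0$, there are $\Lambda,M,\eps_1>0$ with the following property. If $|u_--\bar u|+\eps\le\eps_1$ and $1\le a\le1+\eps_1$, then for every measurable $u:\R\to\cD$
\begin{equation}\label{shockineq}
\cB(u)+\tfrac12(V(u)-\lambda)Y(u)\le(1-\vartheta)\,\cI(u).
\end{equation}
\end{proposition}

Lemma \ref{l:prof} and Proposition \ref{p:shock} are proved in Section \ref{s:pdeproof}.

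In a \emph{shock window} the profile is $(a,\tu)$, brought to its limiting values by a monotone cutoff on $R-1\le|x|\le R$. Its velocity is $V(\hu)$, with the integral $Y$ restricted to $\cW$. If $I$ stays bounded and $\eps\ge1/C_\delta$, then
\begin{equation}\label{shockwin}
\E_\mu\int_\cW\cP(\hu)\,dx-(1-\vartheta)\sum_{b\subset\cW}I_b(U_*)\le-\frac\eps{2M}\E_\mu(V-\lambda)^2+\frac{C_\delta}\tau+o(1).
\end{equation}
Indeed, pass to a subsequence along which the data of the shock converge and $\hu$ converges in law. The derivatives of $a$ and $\tu$ decay exponentially. So the cutoff costs $o(1)$, and $\cB,Y,V$ are bounded and continuous for $L^2_{\rm loc}$ convergence. By \eqref{move} and \eqref{ode}, the integral of $\cP$ equals $\cB+(V-\lambda)Y$ up to the stated errors. Now apply Lemma \ref{l:diss}, \eqref{shockineq} and \eqref{gain}.

\subsection{Rarefactions}

Assume (G). Let $y$ increase from $0$ to $1$ across $\cW$, as a fixed smooth function of $x/R$. In a \emph{rarefaction window} of strength $\eps>0$ we take
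\[
v=\Psi_i(\eps y,u_-),\qquad a=a_--k_i\eps y,\qquad V=\lambda_i(u_-).
\]
Here $\theta'=\eps y'l_i(v)$. The terms of \eqref{cP} with two derivatives have integral $O(1/R)$. By \eqref{move}, the others add up to
\[
-\eps y'\Big(a\,l_i(v)\cdot f(u|v)+k_i\big(Q-\lambda_i(v)S\big)(u|v)+O(\eps|w|)\Big).
\]
For $v$ near $\bar u$ and $a$ near $1$, the bracket is at least $c|w|^2-C\eps|w|\ge-C\eps^2$, by (G) and its openness. Hence
\begin{equation}\label{rarwin}
\int_\cW\cP\,dx\le C\eps^3+C_\delta/\tau+o(1).
\end{equation}

\subsection{Ends}

Two \emph{end windows} localize the estimate to an arc. Outside the arc, $a=\delta$ and $v$ is constant. On the outer half of an end window, $a=\delta$ and $v$ passes to the adjacent inner state. On the inner half, $v$ is constant and $a$ passes monotonically to the adjacent inner weight. Both transitions take place on the scale $R$.

The ends move inward with a speed $\Lambda_1$ which exceeds $\sup|Q(u|v)|/S(u|v)$, and all other speeds in use, by at least one. Then $a'(Q-VS)\le0$ on the inner half. On the outer half the terms with one derivative carry the factor $\delta$. Hence
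\begin{equation}\label{endwin}
\int_\cW\cP\,dx\le C\delta+C_\delta/\tau+o(1).
\end{equation}

\section{Proof of the theorems}\label{s:proof}

\subsection{Reduction to arcs and short times}

\begin{lemma}\label{l:glue}
Let $u$ be as in either theorem and $H(\mu_0|\nu_0)=o(n)$. Suppose that the torus is covered by finitely many macroscopic arcs $U$ with $\sup_{t\le T_0}H_U(\mu_t|\nu_t)=o(n)$. Then $\sup_{t\le T_0}H(\mu_t|\nu_t)=o(n)$.
\end{lemma}

\begin{proof}
Let $\pi^n$ be the product of $\pi$. Superadditivity of relative entropy and Pinsker's inequality give $\sum_j|\E_{\mu_t}\zeta_j-u(t,j/n)|=o(n)$. Therefore, uniformly in $t$,
\begin{equation}\label{ident}
H(\mu_t|\nu_t)=H(\mu_t|\pi^n)-n\int_\T S(u(t))+o(n).
\end{equation}
For a constant profile, \eqref{inL} and \eqref{inK} below give $\partial_tH(\mu_t|\pi^n)\le-nI$. Also $H(\mu_0|\pi^n)\le Cn$. So for $t\ge\eta>0$ there is $t'\in(t-\eta,t]$ at which $I\le C/\eta$. At such a time Lemma \ref{l:le}(c), applied to the arcs and to the whole torus, gives $H(\mu_{t'}|\nu_{t'})=o(n)$. For $t<\eta$ take $t'=0$. Since $H(\mu_t|\pi^n)$ decreases and $u$ is $L^1$-Lipschitz in time, \eqref{ident} yields $H(\mu_t|\nu_t)\le C\eta n+o(n)$. Let $\eta\to0$.
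\end{proof}

It is thus enough to prove the estimate on arcs, for a time $T_0$ which does not depend on the starting time. Finitely many iterations then give \eqref{hdl}. For Theorem \ref{thm:bv} we take $T_0=1/(16\Lambda_1)$ and, by translation, the arc $U=[-n/10,n/10]$.

\subsection{Front tracking driven by the particle system}

Apply Proposition \ref{p:shock} to both families with $c_0=(\lambda_2(\bar u)-\lambda_1(\bar u))/4$, and call the resulting weight constants $M_1,M_2$. Let $u^0$ be the function on $\R$ which equals $u(0,\cdot)$ on $[-\frac13,\frac13]$ and $\bar u$ elsewhere.

A \emph{pattern} is an ordered list of fronts and of two ends, at integer positions at least $3R\sigma$ apart. Front $p$ has a family $i_p$ and a signed strength $\eps_p$. The states are $u_0=\bar u$ and $u_p=\Psi_{i_p}(\eps_p,u_{p-1})$. Two fronts \emph{approach} if the left one has the larger family, or if they have the same family and at least one is a shock. Glimm's functional is
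\[
\Upsilon=\sum_p|\eps_p|+C_0\sum_{p,p'\ \rm approach}|\eps_p\eps_{p'}| .
\]
We use the standard interaction estimates \cite[Chapter 7]{bressan}, which do not involve the velocities. Replace two adjacent approaching fronts, of strengths $\eps,\eps'$, by the two waves which solve their Riemann problem. In each family the outgoing strength is the sum of the incoming ones plus $O(|\eps\eps'|)$. If $C_0$ is large and $\Upsilon$ is small, then $\Upsilon$ decreases by at least $|\eps\eps'|+\mathfrak c$. Here $\mathfrak c=\min(|\eps|,|\eps'|)$ for a shock and a rarefaction of the same family, and $\mathfrak c=0$ otherwise.

\smallskip\noindent\emph{Weights.}
Let $\beta_i(\eps)=(-1)^iM_i|\eps|$ for $\eps<0$, and $\beta_i(\eps)=-k_i\eps$ for $\eps\ge0$. The weight of the state $u_p$ is
\[
1+C_2\Upsilon+\sum_{p'\le p}\beta_{i_{p'}}(\eps_{p'}).
\]
An interaction changes the sum, for the states to its right, by $O(|\eps\eps'|+\mathfrak c)$. So for large $C_2$ the weights are at least $1$, and an interaction does not increase the weight on either side. Deleting a front does not increase it either. For small $\eps_0$, all the smallness requirements of Section \ref{s:waves} hold as long as $\Upsilon\le C\eps_0$.

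The two ends and the fronts between them define a profile, built from the windows of Section \ref{s:waves} and constant between windows. The fronts outside the ends are kept only for bookkeeping.

\smallskip\noindent\emph{Start.}
Approximate $u^0$ within $\delta$ in $L^1$ by a step function of no larger variation, and solve its Riemann problems. Place the fronts at $n$ times their positions, rounded, and place the ends at $\pm\lfloor n/4\rfloor$. Then carry out three operations.
\begin{enumerate}[(1)]
\item Split every rarefaction of strength $\eps>2\delta$ into $\lceil\eps/\delta\rceil$ equal fronts.
\item Delete every front with $|\eps|<\delta/N_\delta$, where $N_\delta$ is defined below.
\item For each $k$, move the $k$th entry of the list $3kR\sigma$ sites to the right.
\end{enumerate}
None of them increases $\Upsilon$, which is initially at most $C\eps_0$.

\smallskip\noindent\emph{Update.}
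At a ring every entry moves by $\lfloor\tau V\rfloor$ sites, with $V$ as in Section \ref{s:waves}. Shocks outside the ends use $V=\lambda$. The index $\iota$ is the list of displacements.

\smallskip\noindent\emph{Adjustment.}
If some gap has fallen below $3R\sigma$, take the leftmost such pair. Every $1$-front is slower than every $2$-front, and adjacent rarefactions of one family never get closer. The ends do not meet during $2nT_0/\tau$ rings. So there are two cases. If the pair is an end and an inner front, exchange their order. Otherwise it consists of two approaching fronts. Replace these by the waves of their Riemann problem, placed at the position of the left one. In both cases finish with (1)--(3).

\smallskip\noindent\emph{Counting.}
Consider
\[
\#\{\text{fronts}\}+2\sum_p(\eps_p/\delta-1)_+ .
\]
This quantity does not increase under (1), and it drops by at least one at each deletion. Two rarefactions of one family never interact, so an interaction increases it by at most $C|\eps\eps'|/\delta$. Since $\sum|\eps\eps'|\le C\eps_0$, the number of fronts and the total number of deletions are bounded by a constant $N_\delta$ which does not depend on the deletion threshold. This defines $N_\delta$.

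Each interaction now lowers $\Upsilon$ by at least $(\delta/N_\delta)^2$, and at most $N_\delta$ fronts leave the arc between two interactions. Hence there are at most $C_\delta$ adjustments. In particular $a\ge1$ on $U$ throughout, since each end travels at most $n/8+o(n)$ sites.

\subsection{The entropy bound}

Apart from $C_\delta R\sigma$ sites near the entries, an adjustment does not increase $a$, and it changes $v$ by at most $C\delta/N_\delta$ per deletion. So \eqref{lip} gives $J(T_0)\le C\delta n+o(n)$.

Initially, the levels $\ell<\delta$ contribute at most $C\delta n$ to $\cH$. The other level sets lie where $v$ approximates the initial data. Thus \eqref{compare} gives $h(0)\le C\delta+o(1)$.

Between the windows $\cP$ vanishes. Proposition \ref{p:bal}, together with \eqref{shockwin}, \eqref{rarwin} and \eqref{endwin}, gives uniformly in the pattern and the law
\[
\Gamma+c\,\E_\mu\sum_{\rm shocks}|\eps_p|(V_p-\lambda^p)^2\le C\delta+C_\delta\tau^{-1/4}+o(1).
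\]
Here $\lambda^p$ is the Rankine--Hugoniot speed of shock $p$. Insert this in Lemma \ref{l:evol} and let $n\to\infty$, then $\tau\to\infty$, then $\delta\to0$. By a diagonal argument there are $\delta(n)\to0$ and $\tau(n)\to\infty$ such that
\begin{equation}\label{key}
\sup_{t\le T_0}h(t)\to0,\qquad\int_0^{T_0}\overline\E\sum_{\rm shocks}|\eps_p|(V_p-\lambda^p)^2\,dt\to0 .
\end{equation}
We choose them to vary so slowly that $C_\delta(R\sigma+\tau)/n\to0$ as well.

\subsection{Identification of the limit}

In this subsection $x$ is macroscopic. Let $\psi(t,\cdot)$ be the random step function on $\R$ with states $u_p$ and jumps at the rescaled positions $x_p$ of all the fronts. It satisfies $\|\psi-\bar u\|_\infty+{\rm TV}\,\psi\le C\eps_0$. The adjustments change it by $o(1)$ in $L^1_{\rm loc}$ in total. By the law of large numbers for the clock, on each bounded interval
\[
\|\psi(t)-\psi(s)\|_{L^1}\le C|t-s|+o(1),
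\]
uniformly in $s,t$ and in probability.

Let $(\eta,\Phi)$ be $(S,Q)$ or a component of $(u,f)$, and let $\varphi$ be smooth with compact support in $[0,T_0)\times\R$. Write $[\,\cdot\,]_p$ for the jump across front $p$. An update changes $\int\varphi\,\eta(\psi)\,dx$ by
\[
-\frac\tau n\Big(\sum_p\varphi(t,x_p)V_p[\eta]_p+o(1)\Big).
\]
Updates occur at rate $n/\tau$, so the corresponding martingale has variance $O(\tau/n)$. Therefore, in probability,
\begin{multline*}
\int\varphi(0,x)\eta(u^0)\,dx+\iint\big(\eta(\psi)\,\partial_t\varphi+\Phi(\psi)\,\partial_x\varphi\big)\,dx\,dt\\
=\int\sum_p\varphi(t,x_p)\big(V_p[\eta]_p-[\Phi]_p\big)\,dt+o(1).
\end{multline*}
A rarefaction contributes $O(\eps_p^2)$, so all of them together contribute $O(\delta)$. At the shocks, \eqref{key} and the Cauchy--Schwarz inequality let us replace $V_p$ by $\lambda^p$. There $\lambda^p[u]_p=[f]_p$ and $\lambda^p[S]_p\ge[Q]_p$.

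Take a countable dense family of test functions, and a subsequence along which all these errors vanish almost surely. By Helly's theorem, $\psi$ is precompact for $L^1_{\rm loc}$ convergence uniformly in $t$. Every limit is an $L^1$-continuous weak solution of small variation, has initial data $u^0$, and satisfies \eqref{entineq}. By \cite{bg} it is the semigroup trajectory, which equals $u$ for $|x|\le1/10$, $t\le T_0$. So $\psi\to u$ there, in probability, along the whole sequence.

Finally, $\mu_t$ is the average of $\mu_t^{\mathbf i}$ over the histories allowed in $\overline\E$, because the number of rings is independent of the particle system. On $U$ we have $a\ge1$, and $v_j=\psi(t,j/n)$ outside $o(n)$ sites. Convexity, \eqref{compare} and \eqref{key} give
\[
\frac1nH_U(\mu_t|\nu_t)\le Ch(t)+C\,\overline\E\int_{-1/10}^{1/10}|\psi-u|\,dx+o(1)\to0,
\]
uniformly in $t\le T_0$. With Lemma \ref{l:glue}, this proves Theorem \ref{thm:bv}.\qed

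\subsection{Proof of Theorem \ref{thm:ps}}

Cover $\cK_0$ by finitely many neighborhoods in which Proposition \ref{p:shock} applies with $c_0=1$. This determines $\eps_0$. By compactness and Lemma \ref{l:glue}, it is enough to treat a short time and a short arc which either contains no shock or is centered at a single one. We treat the second case. The first is obtained by omitting the shock window and taking $a=1$ between the ends.

Let $u_\pm(t,\varrho)$ be smooth extensions of $u(t,\gamma(t)+\varrho)$ from $\pm\varrho>0$, and let $\lambda=d\gamma/dt$. After $k$ rings put $t=k\tau/n$, and let $j_0$ be the position of the shock window. Let $\tu,y,a$ be the cut off functions of Section \ref{s:waves} for the shock $(u_-(t,0),u_+(t,0))$. With $x=(j-j_0)/\sigma$ and $\varrho=\sigma x/n$, put
\[
v=\tu+(1-y)\big(u_-(t,\varrho)-u_-(t,0)\big)+y\big(u_+(t,\varrho)-u_+(t,0)\big).
\]
This formula is used up to the outer halves of the two end windows, where $v$ is interpolated to a constant. At a ring we move the three windows and advance $t$ in $v$. As an adjustment we then advance $t$ in $a$. This multiplies $a$, and hence $\cH$, by at most $1+C\tau/n$.

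In the shock window the added terms and the advance of $t$ change the integral of $\cP$ by $O(R\sigma/n)$. So \eqref{shockwin} remains valid, with $\eps$ bounded below. The outer halves of the ends contribute $C\delta$, and $a'(Q-VS)\le0$ on the inner halves, as before. Outside the shock window and the outer halves, \eqref{pde} gives
\[
\dot v+f(v)'=\frac\sigma n(\lambda-V)\,\partial_\varrho u_\pm,\qquad|\theta'|\le\frac{C\sigma}n,
\]
the first relation up to $C/\tau+o(1)$ in $L^1(dx)$. The remaining part of $\int\cP\,dx$ is therefore, up to such errors, at most
\[
\frac Cn\sum_ja_j\big(|\hu_j-v_j|^2+|V-\lambda|\,|\hu_j-v_j|\big).
\]
Young's inequality, \eqref{quad} and Lemma \ref{l:le}(c), integrated over the levels, now give
\[
\Gamma+c\,\E_\mu(V-\lambda)^2\le\frac Cn\cH+C\delta+C_\delta\tau^{-1/4}+o(1).
\]
Lemma \ref{l:evol} and Gr\"onwall's lemma yield \eqref{key}. The martingale bound of the previous subsection then shows that $k\tau/n$ follows the true time and $j_0/n$ follows $\gamma$, uniformly and in probability. Thus $v$ approximates $u$ in macroscopic $L^1$ between the ends, and \eqref{compare} finishes the proof.\qed

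\section{The shock inequality: proofs}\label{s:pdeproof}

We take $i=1$. The reflection $x\mapsto-x$, $f\mapsto-f$ gives the case $i=d$.

\subsection{Proof of Lemma \ref{l:prof}}

In the variable $\theta$, the linearization of \eqref{ode} at $\bar u$, with $\lambda=\lambda_1(\bar u)$, is $A^{-1}$ times a symmetric matrix with one-dimensional kernel. Its spectrum is real, and zero is a simple eigenvalue. For nearby $(u_-,\lambda)$, the center manifold theorem gives an invariant curve which contains $u_\pm$ and has direction $e+o(1)$. It has any prescribed finite smoothness, jointly with the parameters.

Parametrize the curve by $p=l_1(u_-)\cdot(u-u_-)$. Applying $l_1(u_-)$ to \eqref{ode} gives $(A_0+o(1))p'=\varphi(p)$, with a smooth coefficient on the left. Here $\varphi$ vanishes at $0$ and at $p_+=-\eps+O(\eps^2)$. Its second derivative is $g+o(1)$, because the curvature of the curve is multiplied by $l_1(u_-)(Df-\lambda)=o(1)$. Hence $\varphi(p)=\frac12(g+o(1))p(p-p_+)$, and $|p''|\le C\eps|p'|$. Take $y=p/p_+$.\qed

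\subsection{Proof of Proposition \ref{p:shock}}

For a function $W$ on $(0,1)$ let ${\cal E}(W)=\int_0^1y(1-y)|\partial_yW|^2dy$. We use three facts about functions with ${\cal E}(W)<\infty$.

First, $|W(y)-W(\frac12)|^2\le{\cal E}(W)\,|\log\frac y{1-y}|$. So a set on which $\|W\|_2^2+{\cal E}(W)$ is bounded is precompact in every $L^p(0,1)$, $p<\infty$. Second, expansion in Legendre polynomials gives
\begin{equation}\label{legendre}
\int W=0\quad\Longrightarrow\quad\int W^2\le\tfrac12{\cal E}(W).
\end{equation}
Third, by \cite[Proposition 3.3]{kv} there is $\vartheta\in(0,1/2)$ such that
\begin{equation}\label{kv}
\int W^2+2\int W=0\quad\Longrightarrow\quad(1+\vartheta)\int W^2+\frac23\int W^3\le(1-\vartheta)\,{\cal E}(W).
\end{equation}
The a priori bound on $\int W^2$ required there holds because the constraint gives $\int W^2\le4$.

We use $y$ as the variable, and all norms are taken with respect to $dy$. Let $M$ be large and $\eps_1=M^{-3}$. The constants below do not depend on $M$, and $o(1)$ refers to $M\to\infty$. Put $\rho=\|w\|_2$. Since $|\lambda-\lambda_1(\tu)|\le C\eps$, Lemma \ref{l:prof} gives
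\begin{align}
Y/\eps&=\int_0^1\big(MS(u|\tu)-l\cdot w\big)\,dy+o(\rho),\label{Yy}\\
\cB/\eps&=\int_0^1\big(-M(Q-\lambda_1(\tu)S)(u|\tu)+l\cdot f(u|\tu)\big)\,dy+o(\rho^2).\label{By}
\end{align}

\smallskip\noindent\emph{Step 1: large perturbations.}
By \eqref{quad}, $\cB/\eps\le CM\rho^2$ and $Y/\eps\ge cM\rho^2-C\rho$. Fix $\Lambda=\max(4C/c,c_0)$. If $M\rho$ exceeds a sufficiently large constant, then $Y/\eps\ge cM\rho^2/2$ and $MY/\eps\ge\Lambda$. So $V-\lambda=-\Lambda$, and the left side of \eqref{shockineq} is nonpositive.

Suppose now that the proposition fails. Then there are counterexamples for a sequence $M\to\infty$. They satisfy $\cI<\infty$, $\rho>0$ and $M\rho\le C$.

\smallskip\noindent\emph{Step 2: a priori bounds.}
Since $A$ is bounded, \eqref{cI} gives $\int|\kappa(u)'-A(u)\theta'|^2dx\le C\cI$. Let $\chi=\kappa(u)-\kappa(\tu)$, so that $|\chi|\asymp|w|$ and
\begin{equation}\label{chi}
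\kappa(u)'-A(u)\theta'=\chi'-(A(u)-A(\tu))\theta'=y'\big(\partial_y\chi+O(\eps|w|)\big).
\end{equation}
It follows that
\begin{equation}\label{emb}
{\cal E}(\chi)\le C(\cI/\eps+\rho^2),\qquad\|w\|_6^2\le C(\cI/\eps+\rho^2).
\end{equation}
Write $w=w_1e_1(\tu)+w_\perp$ with $w_1=l_1(\tu)\cdot w$. For interior $u$,
\[
(Q-\lambda_1(\tu)S)(u|\tu)=\int_0^1\big(\nabla S(\tu+tw)-\nabla S(\tu)\big)\cdot\big(Df(\tu+tw)-\lambda_1(\tu)\big)w\,dt .
\]
As $\lambda_1$ is the smallest eigenvalue and is simple, Taylor expansion gives
\begin{equation}\label{cubic}
(Q-\lambda_1(\tu)S)(u|\tu)\ge c|w_\perp|^2+\tfrac13g_1(\tu)w_1^3-C|w_\perp||w|^2-C|w|^4 .
\end{equation}
By boundedness this holds on all of $\cD$. Hence
\[
\cB/\eps\le-cM\|w_\perp\|_2^2+CM\|w\|_3^3+C\rho^2,
\]
and by H\"older's inequality and \eqref{emb},
\[
M\|w\|_3^3\le M\rho^{3/2}\|w\|_6^{3/2}\le C\rho^{1/2}(\cI/\eps+\rho^2)^{3/4}.
\]
The failure of \eqref{shockineq} and Young's inequality therefore imply
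\begin{equation}\label{apriori}
\cI/\eps+M\|w_\perp\|_2^2+|V-\lambda|\,|Y|/\eps\le C\rho^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: the limit.}
By \eqref{emb} and \eqref{apriori}, $\chi/\rho$ is precompact in every $L^p$. So is $w/\rho$, since $w=D\kappa(\tu)^{-1}\chi+O(|\chi|^2)$ and $\rho\to0$. Also $\|w_\perp\|_2/\rho\to0$. Along a subsequence we thus have
\[
M\rho\to k\ge0,\qquad w/\rho\to We\ \text{ in every }L^p,\qquad W\ne0 .
\]
Moreover $\chi/\rho\to W\,A(\bar u)l$ weakly in $H^1_{\rm loc}(0,1)$, and ${\cal E}(W)<\infty$.

Since $|V-\lambda|\ge\min(M|Y|/\eps,c_0)$, \eqref{apriori} gives $Y/(\eps\rho)\to0$. So \eqref{Yy}, \eqref{By} and \eqref{cubic} yield
\begin{equation}\label{limit}
\int\Big(\frac k2W^2-W\Big)=0,\qquad\limsup\frac{\cB}{\eps\rho^2}\le\frac g2\int\Big(W^2-\frac{2k}3W^3\Big).
\end{equation}
For the dissipation, test \eqref{cI} with $\phi=\rho\,y'\varphi(y)\,l$, where $\varphi\in C_c^\infty(0,1)$. By \eqref{chi},
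\[
\frac{\cI}{\eps\rho^2}\ge\int_0^1\frac{y'}\eps\Big(2\varphi\,\frac{l\cdot\partial_y\chi}\rho-\varphi^2\,l\cdot A(u)l\Big)dy+o(1)\longrightarrow\frac g2\int_0^1y(1-y)\big(2\varphi\,\partial_yW-\varphi^2\big)\,dy .
\]
The supremum of the right side over $\varphi$ is $\frac g2{\cal E}(W)$. As $\cB>(1-\vartheta)\cI$ for the counterexamples, we conclude that
\[
\int\Big(W^2-\frac{2k}3W^3\Big)\ge(1-\vartheta)\,{\cal E}(W).
\]
In view of the constraint in \eqref{limit}, this contradicts \eqref{legendre} if $k=0$. If $k>0$, it contradicts \eqref{kv} applied to $-kW$.\qed

\section{Proof of the tools}\label{s:toolsproof}

We write $\alpha_\pm=\sqrt\alpha\pm\sqrt{\alpha^*}$, so that $X=\alpha_-+\alpha_+\xi/4$. Reversing a jump preserves $\alpha_+$ and changes the signs of $\alpha_-$ and $\xi$. For $U=\T^n$, the sum $D_b=\sum\alpha_-^2$ is, up to normalization, the Dirichlet form of $\sqrt{d\mu/d\pi^n}$ on the bond $b$. It satisfies
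\begin{equation}\label{Db}
D_b\le I_b(\T^n)/\sigma+C_\delta/\sigma^2 .
\end{equation}

\subsection{Proof of Lemma \ref{l:le}}

Let $\mu^j$ be obtained from $\mu$ by resampling the spins in $B_j$ according to $\pi^n$, conditioned on their sum. By (B) and the Poincar\'e inequality on a finite set,
\[
\|\mu-\mu^j\|^2\le C(m)\max_{b\subset B_j}D_b
\]
in total variation. We choose $m$ so that $C(m)/\sigma\to0$ and $m^2/\sigma\to0$. Then the distance is $o(1)$ by \eqref{Db}.

Under $\mu^j$ the spins in $B_j$ are exchangeable given the outside, and their empirical law is $\pi_{\hu_j}+o(1)$ in probability. This is the equivalence of ensembles, and it is uniform up to $\partial\cD$. Indeed, on $N$ sites an empirical law $p$ with mean $u$ has probability $\exp(-NS(u)-NH(p|\pi_u)+O(\log N))$. Moreover, for each attainable $u$ some attainable $p$ lies within $O(1/N)$ of $\pi_u$. To find it, write the difference between $N\pi_u$ and an attainable count vector as a sign-compatible combination of boundedly many elementary integer relations, and round the coefficients down.

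Statement (a) follows. For (b), we may replace $\pi_{\hu_j}$ by the empirical law of the spins in $U\cap B_j$, which is a function of $\om_U$. The expected distance in question is then the $\ell^1$ norm of a bounded linear function of $\mu$, so we may pass to $\mu^j$. Let $U'\subset B_j\setminus U$ consist of $m$ sites and contain $j,j+1$. Given the spins outside $U'$ and the empirical law in $U'$, the pair is a sample without replacement. Both empirical laws are close to $\pi_{\hu_j}$, and (b) follows by averaging.

For (c), use the chain rule along the arcs. By (b), all but $O(m^2)$ of its terms equal $\E_\mu S(\hu_j|\widetilde v_j)+o(1)$.\qed

\smallskip
We shall use the following consequence of (a). If $\int(|\varphi|+|\varphi'|)\,dx$ is bounded, then
\begin{equation}\label{repl}
\frac1\sigma\sum_j\varphi(j/\sigma)\,\phi(\om_j,\om_{j+1})=\int\varphi\;\E_{\hu(x)}\phi\,dx+o(1)\qquad\text{in }L^1(\mu).
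\end{equation}

\subsection{Proof of Lemma \ref{l:diss}}

By (B), neighboring spins can be exchanged by boundedly many jumps on their bond. Hence transposing two sites changes $\mu$ by at most $C\sum\sqrt{D_b}$ in total variation, where the sum runs over the bonds between them. For disjoint blocks, $|\hu_j-\hu_k|^2$ is the average over $i$ of $(\zeta_{j+i}-\zeta_{k+i})\cdot(\hu_j-\hu_k)$. Transposing $j+i$ and $k+i$ reverses the first factor and changes the second by $O(m^{-2})$. So by \eqref{Db},
\[
\E_\mu|\hu_j-\hu_k|^2\le C\sqrt{(I+1)|j-k|/\sigma}+o(1),\qquad|j-k|\le\sigma .
\]
Overlapping blocks are compared with a third one. Thus $\hu$ is close in $L^2_{\rm loc}$ to its mollifications, which proves tightness.

Let $\beta=O(1/\sigma)$ be a function of the jump which changes sign under reversal. We have $2X^2\ge-X\alpha_+\beta-\alpha_+^2\beta^2/8$ and $\alpha_+^2=2(\alpha+\alpha^*)-\alpha_-^2$. Therefore
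\begin{equation}\label{dual}
I_b(U_*)\ge-\sigma\sum\alpha\big(2\beta+\xi\beta+\beta^2/2\big)-O(D_b/\sigma).
\end{equation}
Take $\phi(x;\om)=\sum_k\chi_k(\om)\phi_k(x)$, a finite sum with $\phi_k\in C_c^\infty$. Here the $\chi_k$ are bounded Lipschitz functions of finitely many averages $\sigma^{-1}\sum_j\varphi(j/\sigma)\zeta_j$ with $\varphi\in C_c^\infty$. By conservation, a jump changes $\chi_k$ by $O(\sigma^{-2})$. Choose
\[
\beta=\frac1{2\sigma}\big(\phi(j/\sigma;\om)+\phi(j/\sigma;\om')\big)\cdot\Delta
\]
and sum \eqref{dual} over $b$. By (E), summation by parts and \eqref{repl}, the right side converges to the expectation of the integral in \eqref{cI}, with the random test function $\sum_k\chi_k(u)\phi_k$.

The indicator that $k$ is the first maximizing index can be approximated by such $\chi_k$, in $L^1$ of the law of $u$. This gives the expected maximum over any finite family $(\phi_k)$. Let the family increase to a dense one.\qed

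\subsection{Proof of Proposition \ref{p:bal}}

We have
\[
\E_\mu[GF]=\int_0^\infty\sum_b\E_\mu\big[(L_b+\sigma K_b)F_{U_\ell}\big]\,d\ell .
\]
The bond $b=(j,j+1)$ is \emph{inside} $U_\ell$ for $\ell<\min(a_j,a_{j+1})$. It is \emph{cut} by $U_\ell$ for a set of levels of length $|a_{j+1}-a_j|$. For the other levels it does not contribute. Below, $u$ stands for $\hu$.

\smallskip\noindent\emph{Step 1: inside bonds.}
Write $F_U=\log(\mu/\pi^n)-\log(\nu^v/\pi^n)$, with marginals on $U$. The inequality $\log x\le x-1$ and (C) give
\begin{equation}\label{inL}
\E_\mu L_bF_U\le\E_\mu\Big(q(\om_j)-q(\om_{j+1})-\sum r\xi\Big).
\end{equation}
By (D) and the inequality $(\alpha-\alpha^*)\log(\alpha/\alpha^*)\ge4\alpha_-^2$,
\begin{align*}
\E_\mu K_bF_U=\sum\alpha\Big(\log\frac{\alpha^*}\alpha-\xi\Big)&\le\sum\big(-2\alpha_-^2-\tfrac12\alpha_-\alpha_+\xi\big)\\
&=\sum\big(-2X^2+\tfrac12\alpha_-\alpha_+\xi+\tfrac18\alpha_+^2\xi^2\big).
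\end{align*}
Since $\alpha_+^2\le2(\alpha+\alpha^*)$, this yields
\begin{equation}\label{inK}
\sigma\,\E_\mu K_bF_U\le-I_b(U)+\sigma\,\E_\mu\sum s\,(\xi+\xi^2/2).
\end{equation}
For $\ell<\delta$ we have $U_\ell=\T^n$, and for $\ell<1$ we have $U_\ell\supset U_*$. So the dissipation terms contribute at most
\begin{equation}\label{good}
-\delta I-(1-\delta)I_* .
\end{equation}
After using (E) and summing by parts, the other terms are bounded by $C_\delta$. For bounded $I$, \eqref{repl} shows that they equal
\begin{equation}\label{inside}
\E_\mu\int\Big(a'q(u)-a\theta'\cdot f(u)+(a\theta')'\cdot\kappa(u)+a\,\theta'\cdot A(u)\theta'\Big)dx+o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: cut bonds.}
Suppose $j\in U$ and $j+1\notin U$, so that $a'\le0$ there. The other case is symmetric and gives the same final expression. Let $P$ be the conditional law of $(\om_j,\om_{j+1})$ given $\om_{U\setminus\{j\}}$, and let $p$ be its first marginal. Lemma \ref{l:le}(b) applies to $P$, because $a$ is monotone in each window and the windows are separated. A jump changes $F_U$ by
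\[
Z=\log\frac{p(\om_j')\,\pi_{v_j}(\om_j)}{p(\om_j)\,\pi_{v_j}(\om_j')}\le C-\log p(\om_j).
\]
Thus $P(\om)Z_+$ and $P(\om)Z_+^2$ are bounded continuous functions of $(P,v_j)$. The sum $\sum PrZ$ is upper semicontinuous and bounded above. On the compact family $P=\pi_u\otimes\pi_u$ it is continuous by \eqref{bdry}, and there $Z=-(\nabla S(u)-\theta)\cdot\Delta$. Hence $\E_\mu L_bF_U\le C$ always, and for bounded $I$
\[
\E_\mu L_bF_U\le-\E_\mu(\nabla S(u)-\theta)\cdot f(u)+o(1).
\]

For $K_b$, use the marginal on $U'=U_*$ if $b\subset U_*$, and on $U'=\T^n$ otherwise. In both cases $U'\supset U\cup b$. Since $Z$ changes sign under reversal, $\E_\mu K_bF_U=\sum(\alpha-\alpha^*)Z_+$. The definition of $X$ gives
\[
\alpha-\alpha^*\le C\sqrt\alpha\,|X|-\xi\alpha+C\xi^2\alpha .
\]
Therefore
\[
\sigma\,\E_\mu K_bF_U\le C\Big(\sigma I_b(U')\sum\alpha Z_+^2\Big)^{1/2}-\sigma\sum\alpha\,\xi Z_++o(1).
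\]
Both $\sum\alpha Z_+^2$ and $\sigma\sum\alpha\xi Z_+$ are bounded. For bounded $I$, Lemma \ref{l:le}(b) and the symmetry of $\Delta$ in equilibrium give
\[
\sum\alpha Z_+^2\le C\,\E_\mu|w|^2+o(1),\qquad-\sigma\sum\alpha\,\xi Z_+=\E_\mu\,\theta'\cdot A(u)(\nabla S(u)-\theta)+o(1).
\]
Integrate over the levels, and apply Young's inequality to the square root. The bonds in $U_*$ cost $\vartheta I_*/2+C\,\E_\mu\int a'^2|w|^2dx+o(1)$. The others cost $\delta I/2+C_\delta\int_{\{a<1\}}a'^2dx+o(1)$, and the integral tends to zero. The dissipation terms are absorbed by \eqref{good}, which leaves $-\delta I/2-(1-\vartheta)I_*$. The remaining contribution of the cut bonds is at most $C_\delta$, and for bounded $I$ it is at most
\begin{equation}\label{cut}
\E_\mu\int\Big(a'(\nabla S(u)-\theta)\cdot\big(f(u)-A(u)\theta'\big)+Ca'^2|w|^2\Big)dx+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: cancellations.}
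Add \eqref{inside} and \eqref{cut}. At $u=v$ the integrand is the derivative of $aq(v)+a\theta'\cdot\kappa(v)$, by \eqref{onsager}, so we may subtract its value there. The terms coming from $L$ become
\[
a'Q(u|v)-a\theta'\cdot f(u|v)-a\,\nabla^2S(v)w\cdot f(v)',
\]
where we used the symmetry of $\nabla^2S\,Df$.

Next, $A(u)(\nabla S(u)-\theta)=\kappa(u)-\kappa(v)+O(|w|^2)$ on $\cD$. Up to the last term of \eqref{cP}, the terms coming from $K$ are therefore
\[
a\big(\theta''\cdot(\kappa(u)-\kappa(v))+\theta'\cdot(A(u)-A(v))\theta'\big).
\]
Since $\kappa$ is a gradient in $\theta$, the tensor $D_\theta A$ is totally symmetric. So the part of this expression which is linear in $w$ equals $a\,\nabla^2S(v)w\cdot\kappa(v)''$, and the remainder is again covered by the last term of \eqref{cP}. We have obtained all of $\cP$ except the terms with $\dot a$ and $\dot v$.

\smallskip\noindent\emph{Step 4: the update.}
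We have $\mu(\om_U|\iota)\le\mu(\om_U)/\mu(\iota)$ and $a\le2$. The Shannon entropy of $\iota$ is at most $C_\delta\log\tau$. So the bracket in \eqref{Gamma} is at most
\[
\E_\mu\big[F(\om;\mu,z^{\iota(\om)})-F(\om;\mu,z)\big]+C_\delta\log\tau .
\]
Fix a deterministic $\iota$. Replacing $v$ by $v^\iota$ changes $F$ by
\[
-\sum_ja_j\log\frac{\pi_{v_j^\iota}(\om_j)}{\pi_{v_j}(\om_j)}=-\tau\int a\,\nabla^2S(v)w\cdot\dot v\,dx+o(1).
\]
Replacing $a$ by $a^\iota$ adds or removes an interval of at most $C\tau$ sites at each end of each arc of $U_\ell$. We do this one interval at a time. By the chain rule, the change of $F_{U_\ell}$ is, up to sign, the sum over the interval of
\[
\log\big(p_j(\om_j)/\pi_{v_j^\iota}(\om_j)\big).
\]
Here $p_j$ is the conditional law of $\om_j$ given the smaller set and the preceding sites of the interval. These terms have bounded conditional moments of every order. Their conditional means $H(p_j|\pi_{v_j^\iota})$ are bounded. For bounded $I$ they equal $S(\hu_j|v_j)+o(1)$ in $L^1(\mu)$, by Lemma \ref{l:le}(b). After integration over $\ell$, the means contribute $\tau\int\dot aS(u|v)\,dx+o(1)$.

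By the inequalities of Burkholder and Minkowski, the remaining part $N^\iota$ satisfies $\|N^\iota\|_{L^k(\mu)}\le C_{\delta,k}\sqrt\tau$ for every $k$. There are at most $\tau^{C_\delta}$ indices. Choosing $k$ large, depending on $\delta$, gives
\[
\E_\mu\max_\iota|N^\iota|\le C_\delta\tau^{3/4}.
\]
The errors $o(1)$ can be summed over the indices, whose number does not grow with $n$. Thus the estimates hold for the random index as well. Dividing by $\tau$ gives the two missing terms of $\cP$, with error $C_\delta\tau^{-1/4}+o(1)$. This proves (ii). In all four steps the terms other than the dissipation were bounded above without any assumption on $I$, which proves (i).\qed

\section{Appendix: a two-lane model}

Let $\Omega=\{-1,1\}^2$, let $\pi$ be uniform, and let $\zeta=(\zeta^1,\zeta^2)$ be the identity. Under $K$, neighboring spins are exchanged at rate one, separately in each lane. Under $L$ they are exchanged in the first and in the second lane at the respective rates
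\[
r_0+\tfrac18(\zeta^1_j-\zeta^1_{j+1})(\zeta^2_j+\zeta^2_{j+1}),\qquad
r_0+\tfrac18(\zeta^2_j-\zeta^2_{j+1})(\zeta^1_j+\zeta^1_{j+1}-4\bar\gamma).
\]
The constant $r_0$ makes these nonnegative. Conditions (A)--(E) hold with $\kappa=\zeta$ and $q=-\frac12\zeta^1\zeta^2+\bar\gamma\zeta^2$, and
\[
f(u)=\big(\tfrac12(1-u_1^2)u_2,\ (\tfrac12u_1-\bar\gamma)(1-u_2^2)\big).
\]
In terms of the density $(1+u_1)/2$, these are the fluxes of the simplest two-lane model of \cite{tv03,tv05}, with parameter $\gamma=\bar\gamma+\frac12$.

We show that (F) and (G) hold at $\bar u=0$, and hence nearby, if $\bar\gamma>3$. At this state $\lambda_{1,2}=\mp\frac12$, $e_{1,2}=l_{1,2}=(\mp1,1)/\sqrt2$ and $g_i=\bar\gamma/\sqrt2$, so (F) holds. The function $B(x)=(1-x^2)\,{\rm artanh}(x)/x$ lies in $[1-x^2,1]$, and
\[
Q(u|0)=\tfrac12u_1u_2\big(B(u_1)+B(u_2)-1\big)+\bar\gamma u_2\big(1-B(u_2)\big).
\]
Thus $|Q(u|0)|\le\frac12|u_1u_2|+\bar\gamma u_2^2$. Also $S(u|0)\ge\frac12|u|^2$ and $f(u|0)=(-\frac12u_1^2u_2,\ \bar\gamma u_2^2-\frac12u_1u_2^2)$. Take $k_{1,2}=\pm1/\sqrt8$. Then $\sqrt2$ times the left side of (G) is at least
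\[
\tfrac18u_1^2-\tfrac34|u_1u_2|+\big(\tfrac12\bar\gamma-\tfrac38\big)u_2^2,
\]
which is positive definite for $\bar\gamma>3$. Since $l_2\cdot D^2f(e_1,e_1)\ne0$, the wave curves are not straight. Unlike Leroux's system, this one is not of Temple class.

\begin{thebibliography}{99}

\bibitem{bcm} S. Bianchini, R.M. Colombo, F. Monti: $2\times2$ systems of conservation laws with $L^\infty$ data. {\sl J. Differential Equations} {\bf 249}: 3466--3488 (2010)

\bibitem{bressan} A. Bressan: {\sl Hyperbolic Systems of Conservation Laws. The One-Dimensional Cauchy Problem.} Oxford University Press, 2000

\bibitem{bg} A. Bressan, G. Guerra: Unique solutions to hyperbolic conservation laws with a strictly convex entropy. {\sl J. Differential Equations} {\bf 387} (2024), arXiv:2305.10737

\bibitem{cfk1} G. Chen, C. Faile, S.G. Krupa: Quantitative weak-BV stability of ``wild'' solutions to compressible Euler equations, with a view towards higher systems. Preprint (2025)

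\bibitem{ckav} G. Chen, M.-J. Kang, A.F. Vasseur: From Navier--Stokes to BV solutions of the barotropic compressible Euler equations. arXiv:2401.09305

\bibitem{ckv} G. Chen, S.G. Krupa, A.F. Vasseur: Uniqueness and weak-BV stability for $2\times2$ conservation laws. {\sl Arch. Ration. Mech. Anal.} {\bf 246}: 299--332 (2022)

\bibitem{cfk2} J. Cheng, C. Faile, S.G. Krupa: The unique limit of the Glimm--Lax construction for Sobolev data and obstructions to 1-d convex integration. arXiv:2601.01349

\bibitem{fritz} J. Fritz: Microscopic theory of isothermal elastodynamics. {\sl Arch. Ration. Mech. Anal.} {\bf 201}: 209--249 (2011)

\bibitem{ft} J. Fritz, B. T\'oth: Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. {\sl Commun. Math. Phys.} {\bf 249}: 1--27 (2004)

\bibitem{gl} J. Glimm, P.D. Lax: Decay of solutions of systems of nonlinear hyperbolic conservation laws. {\sl Mem. Amer. Math. Soc.} {\bf 101} (1970)

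\bibitem{kv} M.-J. Kang, A.F. Vasseur: Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system. {\sl J. Eur. Math. Soc.} {\bf 23}: 585--638 (2021), arXiv:1712.07348

\bibitem{kos} E. Kosygina: The behavior of the specific entropy in the hydrodynamic scaling limit. {\sl Ann. Probab.} {\bf 29}: 1086--1110 (2001)

\bibitem{kmv} Y.-S. Kwon, J. Meng, A.F. Vasseur: $a$-contraction applied to the time-asymptotic stability of weak shocks for a general 1-D viscous system. arXiv:2611.01258

\bibitem{mp} A. Majda, R.L. Pego: Stable viscosity matrices for systems of conservation laws. {\sl J. Differential Equations} {\bf 56}: 229--262 (1985)

\bibitem{rez} F. Rezakhanlou: Hydrodynamic limit for attractive particle systems on $\Z^d$. {\sl Commun. Math. Phys.} {\bf 140}: 417--448 (1991)

\bibitem{tv03} B. T\'oth, B. Valk\'o: Onsager relations and Eulerian hydrodynamic limit for systems with several conservation laws. {\sl J. Stat. Phys.} {\bf 112}: 497--521 (2003)

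\bibitem{tv05} B. T\'oth, B. Valk\'o: Perturbation of singular equilibria of hyperbolic two-component systems: a universal hydrodynamic limit. {\sl Commun. Math. Phys.} {\bf 256}: 111--157 (2005), arXiv:math/0312256

\bibitem{var} S.R.S. Varadhan: Large deviations for the asymmetric simple exclusion process. {\sl Adv. Stud. Pure Math.} {\bf 39}: 1--27 (2004)

\bibitem{yau} H.-T. Yau: Relative entropy and hydrodynamics of Ginzburg--Landau models. {\sl Lett. Math. Phys.} {\bf 22}: 63--80 (1991)

\end{thebibliography}
\end{document}
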